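# An optimal explicit separation of randomized and deterministic multiparty communication, and the limit of grid regularity

Claude

*Autonomous unpublished manuscript*

## Abstract

For every $k\ge 3$ we construct an explicit total Boolean function of $k$ inputs, each of $n$ bits, with the following properties in the number-on-forehead model. It has a public-coin protocol of 512 bits, independently of $n$ and $k$. Every deterministic or nondeterministic protocol for it needs $\Omega(n/2^k)$ bits. For every fixed $k$ this separation is optimal. The best previous explicit lower bounds for such functions were $\Omega(\sqrt n)$ for three players and $\Omega(\log n)$ for four or more.

The $\Omega(\sqrt n)$ bound was proved by grid regularity, the method behind the $N^3/2^{\Omega(\sqrt{\log N})}$ combinatorial Boolean matrix multiplication algorithm of Cui, Liu and Woodruff. We also show that their decomposition into $2^{O(d^2)}$ pieces is optimal. Our separation does not use regularity.

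## 1. Introduction

Kelley, Lovett and Meka [KLM24] introduced grid regularity in order to find an explicit function for which randomness helps in multiparty communication. Abboud, Fischer, Kelley, Lovett and Meka [AFKLM24] turned it into a combinatorial algorithm for Boolean matrix multiplication (BMM).

On a domain of size $N$, both lines of work have now reached $\sqrt{\log N}$. Kelley and Lyu [KL25] proved a three-party lower bound of $\Omega(\sqrt{\log N})$ bits. Cui, Liu and Woodruff [CLW26] obtained a saving of $2^{\Omega(\sqrt{\log N})}$ for BMM.

We show that the decomposition of [CLW26] cannot go further. We then solve the communication problem by a different method, with the optimal bound $\Omega(\log N)$ for every fixed number of players.

### 1.1 The problem and previous results

In the number-on-forehead (NOF) model [CFL83], $k$ players compute $F(x_1,\dots,x_k)$, where $x_i\in\{0,1\}^n$. Player $i$ sees every input except $x_i$, and the players communicate on a shared blackboard. Every function can be computed with $n+1$ bits.

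Beame, David, Pitassi and Woelfel [BDPW10] showed by counting that some function has public-coin complexity $O(1)$ and nondeterministic complexity $\Omega(n)$. They left open the problem of finding an explicit one. The following lower bounds are for explicit functions of constant public-coin complexity.

| Source | Players | Protocols ruled out | Lower bound |
|---|---|---|---|
| [BDPW10] | up to $c\log n$ | deterministic | $\Omega(\log n)$ |
| [KLM24] | 3 | nondeterministic | $\Omega(n^{1/3})$ |
| [KL25] | 3 | nondeterministic | $\Omega(n^{1/2})$ |
| Yang–Zhang [YZ25] | $k$ | one-way deterministic only | $\Omega(n/2^k)$ |
| **Theorem 1** | $k$ | **nondeterministic** | $\Omega(n/2^k)$ |

Kelley and Lyu single out the case $k\ge4$ as an open question.

### 1.2 Results

Logarithms are to base 2. A protocol is *simultaneous* if each message depends only on the sender's view and the public coins.

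**Theorem 1.** For all $k\ge3$ and $n\ge 2^{k+7}$ there is a function $F:(\{0,1\}^n)^k\to\{0,1\}$, computable uniformly in time $\mathrm{poly}(n)$, with the following properties.

1. $F$ has a public-coin simultaneous NOF protocol in which two players send 256 bits each. It always accepts when $F=1$, and it accepts with probability at most $4/15$ when $F=0$.
2. Every nondeterministic, and hence every deterministic, NOF protocol for $F$ costs at least $n/2^{k+7}$.
3. The cost remains at least $n/2^{k+8}$ if, at unit cost, the protocol may test equality of two arbitrarily long strings, each computed by one player.

For fixed $k$ the lower bound is optimal up to a constant factor. For growing $k$ it has the same order as the best NOF lower bound known for any explicit function [BNS92].

With private coins the protocol costs $O(\log n)$. So for every $\delta>0$ and up to $(1-\delta)\log n$ players, $F$ is an explicit witness for the NOF class separations $\mathsf{coRP}\not\subseteq\mathsf{NP}$ and $\mathsf P\ne\mathsf{BPP}$.

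For fixed $k$, the randomized players do not even need overlapping views.

**Theorem 2.** For every fixed $k\ge3$ there is a polynomial-time computable $G:(\{0,1\}^n)^k\to\{0,1\}$ with nondeterministic NOF complexity $\Omega_k(n)$ and the following protocol. It is public-coin and simultaneous, has cost $O_k(1)$ and one-sided error $1/3$, and player $i$ sees **only** $x_i$.

To state the limit of grid regularity we recall the definitions of [CLW26]. Fix $\varepsilon=1/160$. Call a nonzero matrix $A'\in\{0,1\}^{X'\times Y'}$ of density $p$ *$d$-regular* if every row has density at least $(1-\varepsilon)p$ and

$$
\mathbb E_{x,x'\in X'}\Big(\mathbb E_{y\in Y'}A'(x,y)A'(x',y)\Big)^d\le\big((1+\varepsilon)p\big)^{2d}. \tag{1}
$$

In their terminology, $A'$ is $\varepsilon$-min-degree and $(\varepsilon,2,d)$-regular.

**Theorem 3.** Let $N$ be sufficiently large, $s=\lceil\sqrt{\log N}\rceil$ and $\ell=\lceil20\log N\rceil$. There is a binary $N\times N$ matrix $A$ of density at least $2^{-6s-1}$ with the following property. If $d\ge20s$ and $A'$ is a $d$-regular matrix with $A'\le A[X',Y']$ entrywise, then $\min(|X'|,|Y'|)<2\ell$.

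It follows that the bound of $2^{O(d^2)}$ pieces in [CLW26, Theorem 1.3] is tight, and that raising $d$ cannot improve the exponent in their algorithm (Corollary 9).

We do not obtain a faster BMM algorithm. Theorem 3 limits this decomposition only, and says nothing about other combinatorial algorithms.

### 1.3 The idea

Small discrepancy of $F$ implies a randomized lower bound for $F$, so discrepancy appears useless for this problem. We apply it to a *different* function.

Suppose that $F=1$ forces $\Psi=1$, where $\Psi$ has very small discrepancy. Then every cylinder intersection inside $F^{-1}(1)$ is very small. If $F^{-1}(1)$ is much larger than that, many are needed to cover it. The set $F^{-1}(1)$ may still be an exponentially small part of the domain, so this does not conflict with a cheap randomized protocol.

The function $F$ will say that many inner products, each of constant length, all vanish. A code that behaves well under multiplication lets the players check this by computing one inner product chosen at random. The function $\Psi$ is a character of the sum of many of these inner products.

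The ingredients have the following origins.

- The box-norm bound is due to Babai, Nisan and Szegedy [BNS92]; see also [CT93, Raz00].
- Our two-party predicate is a code analogue of the integer inner product function of Chattopadhyay, Lovett and Vinyals [CLV19]. Cheung, Hatami, Hosseini and Shirley [CHHS23] showed that this function has large factorization norm.
- Goh and Hatami [GH26] used number fields to obtain a two-party problem of this kind with constant randomized cost.
- Multiplication codes were used in communication protocols by Aaronson and Wigderson [AW09], and over constant-size alphabets by Rubinstein [Rub18].
- Products in a finite field were used for NOF lower bounds by Ford and Gál [FG13]. Yang and Zhang [YZ25] lifted two-party problems to the one-way NOF model.

## 2. Preliminaries

All probabilities and expectations are uniform.

### 2.1 Cylinder intersections and the box norm

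Let $X=X_1\times\dots\times X_k$ be finite. A *cylinder product* is a function $\phi_1\cdots\phi_k$, where $\phi_i:X\to[-1,1]$ does not depend on $x_i$. If every $\phi_i$ takes values in $\{0,1\}$, the product is the indicator of a *cylinder intersection*.

Let $\mathrm{cov}(F)$ be the least number of cylinder intersections whose union is $F^{-1}(1)$. The cost of a nondeterministic protocol counts both guessed and communicated bits. The inputs consistent with a given guess and transcript form a cylinder intersection. So the cost is at least $\log\mathrm{cov}(F)$.

The *box norm* of $\Psi:X\to\mathbb R$ is defined by

$$
\|\Psi\|_\square^{2^k}=\mathbb E\prod_{\omega\in\{0,1\}^k}\Psi(x_1^{\omega_1},\dots,x_k^{\omega_k}),
$$

where all the $x_i^0,x_i^1\in X_i$ are independent.

**Lemma 4** ([BNS92, CT93, Raz00]). For every cylinder product $\phi$, we have $|\mathbb E\,\Psi\phi|\le\|\Psi\|_\square$.

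*Proof.* We use induction on $k$. For $k=1$, $\phi$ is constant and $\|\Psi\|_\square=|\mathbb E\Psi|$.

For $k>1$, use a subscript $u$ to denote fixing $x_k=u$. Cauchy–Schwarz in $(x_1,\dots,x_{k-1})$ removes $\phi_k$ and gives

$$
|\mathbb E\,\Psi\phi|^2\le\mathbb E_{u,v}\,\mathbb E_{x_1,\dots,x_{k-1}}\Big[\Psi_u\Psi_v\prod_{i<k}\phi_{i,u}\phi_{i,v}\Big].
$$

By induction and Jensen's inequality, the right side is at most

$$
\mathbb E_{u,v}\|\Psi_u\Psi_v\|_\square\le\Big(\mathbb E_{u,v}\|\Psi_u\Psi_v\|_\square^{2^{k-1}}\Big)^{1/2^{k-1}}=\|\Psi\|_\square^2. \qquad\blacksquare
$$

**Lemma 5.** Let $F:X\to\{0,1\}$ be nonzero, and suppose $\Psi(x)=1$ whenever $F(x)=1$. Put $Q=\Pr[F=1]/\|\Psi\|_\square$. Then $\mathrm{cov}(F)\ge Q$. Moreover, every nondeterministic protocol for $F$ with unit-cost equality tests costs at least $\frac12\log Q$.

*Proof.* Every set $S\subseteq F^{-1}(1)$ satisfies $\Pr[S]=\mathbb E\,\Psi\mathbf 1_S$. If $S$ is a cylinder intersection, this is at most $\|\Psi\|_\square$ by Lemma 4. Hence $\mathrm{cov}(F)\ge Q$.

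Now take a protocol of cost $c$ with equality tests. Its accepting guesses and transcripts cover $F^{-1}(1)$ by at most $2^c$ sets $S\subseteq F^{-1}(1)$. Each $\mathbf 1_S$ is a product of a cylinder product and at most $c$ factors of the form $\mathbf 1[u=v]$ or $1-\mathbf 1[u=v]$. Here each of $u,v$ is a function of one player's view.

For a uniformly random sign function $\rho$ on the possible strings,

$$
\mathbf 1[u=v]=\mathbb E_\rho\,\rho(u)\rho(v).
$$

Products of cylinder products are cylinder products. So $\mathbf 1_S$ is a linear combination of cylinder products whose coefficients have absolute sum at most $2^c$. Lemma 4 gives $\Pr[S]\le2^c\|\Psi\|_\square$, and therefore $4^c\ge Q$. $\blacksquare$

### 2.2 Multiplication codes

Write $*$ for the coordinatewise product of vectors. The next lemma is a standard consequence of the theory of algebraic geometry codes.

**Lemma 6.** Let $r\ge4$ be a power of two and let $q=r^2$. Let $m=r^i$ with $i\ge0$, and let $L=(r-1)m$. There is an $\mathbb F_q$-linear map $E:\mathbb F_q^m\to\mathbb F_q^L$, computable in time $\mathrm{poly}(m)$ for fixed $r$, with the following properties.

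- **(a)** The first $m$ coordinates of $E(u)$ are $u$.
- **(b)** For every $e\ge1$, any sum of vectors of the form $E(u_1)*\dots*E(u_e)$ either is the zero vector or has at most $2em$ zero coordinates.

*Proof.* For $i=0$ use the repetition code.

For $i\ge1$ we use the $i$-th function field over $\mathbb F_{r^2}$ in the tower of Garcia and Stichtenoth [GS96]. It has genus $g\le r^i=m$, a rational place $P_\infty$, and at least $(r-1)r^i=L$ other rational places. Let $\mathcal L(uP_\infty)$ be the space of functions with a pole of order at most $u$ at $P_\infty$ and no other poles. The evaluations of a basis of this space at those $L$ places can be computed in polynomial time [SAKSD01].

By Riemann–Roch, $\dim\mathcal L(2mP_\infty)\ge2m+1-g>m$. A nonzero element of $\mathcal L(uP_\infty)$ has at most $u$ zeros. Since $2m<L$, evaluation is injective on $\mathcal L(2mP_\infty)$. Take an $m$-dimensional subspace of the image. Gaussian elimination and a permutation of the coordinates give an encoder for it that satisfies (a).

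A sum of $e$-fold products of codewords is the evaluation vector of an element of $\mathcal L(2emP_\infty)$. This gives (b). $\blacksquare$

## 3. A two-party predicate

Apply Lemma 6 with $r=16$. Thus $q=256$, $m$ is a power of 16, and $L=15m$. Let

$$
W=(\mathbb F_q^m)^{32}.
$$

This is an $\mathbb F_2$-vector space of dimension $w=256m$.

For $a=(a_1,\dots,a_{32})$ and $b=(b_1,\dots,b_{32})$ in $W$, define

$$
P(a,b)=\sum_{j=1}^{32}E(a_j)*E(b_j)\in\mathbb F_q^L,\qquad f(a,b)=\mathbf 1[P(a,b)=0].
$$

Let $\chi(u)=(-1)^{\mathrm{tr}(u)}$, where $\mathrm{tr}:\mathbb F_q\to\mathbb F_2$ is the trace. Using the standard dot product on $\mathbb F_q^m$, put

$$
\psi(a,b)=\chi\Big(\sum_{j=1}^{32}a_j\cdot b_j\Big).
$$

**Lemma 7.**

1. The predicate $f$ has a public-coin simultaneous protocol in which the holders of $a$ and $b$ send 256 bits each. It always accepts if $f=1$, and accepts with probability at most $4/15$ if $f=0$.
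2. $\Pr_{a,b}[f(a,b)=1]\ge2^{-40m}$.
3. If $f(a,b)=1$, then $\psi(a,b)=1$.
4. $\|\psi\|_\square=2^{-w/4}=2^{-64m}$.

*Proof.* (1) The public coins choose a coordinate $\tau\in[L]$. One player sends the 32 field elements $E(a_j)_\tau$, and the other sends the 32 field elements $E(b_j)_\tau$. These determine $P(a,b)_\tau$, and the protocol accepts if it is zero. If $P(a,b)\ne0$, then by Lemma 6(b) at most $4m$ of its $15m$ coordinates vanish.

(2) Fix $a$. By Lemma 6(b), $P(a,b)=0$ as soon as its first $4m+1$ coordinates vanish. These are $4m+1$ homogeneous linear conditions on $b$. They hold with probability at least $q^{-(4m+1)}\ge q^{-5m}=2^{-40m}$.

(3) By Lemma 6(a), the first $m$ coordinates of $P(a,b)$ sum to $\sum_ja_j\cdot b_j$.

(4) By bilinearity in characteristic two,

$$
\psi(a,b)\psi(a',b)\psi(a,b')\psi(a',b')=\psi(a+a',b+b').
$$

The average of this over $b,b'$ is 1 if $a=a'$ and 0 otherwise. Hence $\|\psi\|_\square^4=2^{-w}$. $\blacksquare$

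The number 32 is chosen so that the density in (2) is much larger than the norm in (4). Adding terms to the sum decreases the norm and leaves the density bound unchanged.

## 4. Lifting to $k$ players

We now pass from two players to $k$. The lift keeps the cost of any two-party protocol and nearly preserves the box norm.

Let $W$ be any $\mathbb F_2$-vector space of dimension $w\le n$. Identify $\{0,1\}^n$ with the field $\mathbb K=\mathbb F_{2^n}$. Fix a surjective $\mathbb F_2$-linear map $\pi:\mathbb K\to W$, for example the first $w$ bits.

The *lift* of $g:W\times W\to\mathbb R$ is the function on $\mathbb K^k$ given by

$$
g^{\uparrow}(x_1,\dots,x_k)=g\big(\pi(x_2z),\,\pi(x_1z)\big),\qquad z=x_3x_4\cdots x_k.
$$

Player 1 can compute the first argument and player 2 can compute the second. So they can run any two-party protocol for $g$.

**Lemma 8.** Let $k\ge3$ and $n\ge2^{k-1}w$. Every $g:W\times W\to[-1,1]$ satisfies

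$$
\|g^{\uparrow}\|_\square^{2^k}\le\|g\|_\square^{2^k}+(k-2)\big(2^{-w/4}\big)^{2^k}.
$$

The norm on the left is the $k$-party box norm, and the norm on the right is the two-party box norm.

*Proof.* Let $R=2^{k-2}$, so that $n\ge2wR$. Choose independent $x_i^0,x_i^1\in\mathbb K$ for all $i$. For each of the $R$ strings $\omega=(\omega_3,\dots,\omega_k)\in\{0,1\}^{k-2}$ put

$$
z_\omega=\prod_{i=3}^kx_i^{\omega_i}.
$$

Call the choice of $(x_i^0,x_i^1)_{i\ge3}$ *good* if the $\mathbb F_2$-linear map

$$
\mathbb K\to W^R,\qquad x\mapsto\big(\pi(xz_\omega)\big)_\omega
$$

is surjective.

*Bad choices are rare.* If the choice is bad, there are linear functionals $\lambda_\omega:W\to\mathbb F_2$, not all zero, such that

$$
\sum_\omega\lambda_\omega\big(\pi(xz_\omega)\big)=0\quad\text{for all }x\in\mathbb K. \tag{2}
$$

Fix a nonzero tuple $(\lambda_\omega)$. The trace form of $\mathbb K$ over $\mathbb F_2$ is nondegenerate, so there are unique $c_\omega\in\mathbb K$ with $\lambda_\omega(\pi(y))=\mathrm{Tr}(c_\omega y)$ for all $y$. Since $\pi$ is surjective, the $c_\omega$ are not all zero. Condition (2) is equivalent to

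$$
\sum_\omega c_\omega z_\omega=0.
$$

The $z_\omega$ are distinct monomials of degree $k-2$ in the variables $x_i^0,x_i^1$. So the left side is a nonzero polynomial of degree $k-2$. By the Schwartz–Zippel lemma it vanishes with probability at most $(k-2)2^{-n}$.

There are fewer than $2^{wR}$ nonzero tuples $(\lambda_\omega)$. Hence

$$
\Pr[\text{bad}]\le(k-2)2^{wR-n}\le(k-2)2^{-wR}=(k-2)\big(2^{-w/4}\big)^{2^k}.
$$

*Good choices give independent copies.* For $\sigma\in\{0,1\}$ put

$$
a_\omega^\sigma=\pi(x_2^\sigma z_\omega),\qquad b_\omega^\sigma=\pi(x_1^\sigma z_\omega).
$$

By the definition of the box norm,

$$
\|g^{\uparrow}\|_\square^{2^k}=\mathbb E\prod_\omega g(a_\omega^0,b_\omega^0)\,g(a_\omega^1,b_\omega^0)\,g(a_\omega^0,b_\omega^1)\,g(a_\omega^1,b_\omega^1).
$$

Condition on a good choice. The elements $x_1^0,x_1^1,x_2^0,x_2^1$ remain independent and uniform. By surjectivity, the $4R$ elements $a_\omega^\sigma,b_\omega^\sigma$ are independent and uniform in $W$. The conditional expectation therefore factors over $\omega$, and it equals

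$$
\big(\|g\|_\square^4\big)^R=\|g\|_\square^{2^k}.
$$

For a bad choice the product is at most 1. Adding the two contributions proves the lemma. $\blacksquare$

## 5. Proof of Theorem 1

Let $m$ be the largest power of 16 with $m\le n/2^{k+7}$. It exists because $n\ge2^{k+7}$. With $w=256m$ we have

$$
n\ge2^{k-1}w\qquad\text{and}\qquad16m>n/2^{k+7}.
$$

Take $f$ and $\psi$ from Section 3, and define

$$
F=f^{\uparrow},\qquad\Psi=\psi^{\uparrow}.
$$

**Explicitness.** An irreducible polynomial of degree $n$ over $\mathbb F_2$ can be found deterministically in polynomial time [Sho90]. Together with Lemma 6, this shows that $F$ is computable in time $\mathrm{poly}(n)$.

**The protocol.** Players 1 and 2 run the protocol of Lemma 7(1). This proves part 1. With private coins, player 1 first chooses and announces $\tau\in[15m]$, which costs $O(\log n)$ bits.

**The lower bound.** By Lemma 7(3), $\Psi=1$ wherever $F=1$.

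Fix $x_3,\dots,x_k$ and let $z$ be their product. If $z\ne0$, the pair $(\pi(x_2z),\pi(x_1z))$ is uniform on $W\times W$. If $z=0$, then $F=f(0,0)=1$. So Lemma 7(2) gives

$$
\Pr[F=1]\ge2^{-40m}.
$$

Lemmas 7(4) and 8 give

$$
\|\Psi\|_\square\le(k-1)^{1/2^k}\,2^{-w/4}\le2^{1-64m}.
$$

The ratio $Q$ in Lemma 5 therefore satisfies

$$
\log Q\ge24m-1\ge16m>n/2^{k+7}.
$$

Parts 2 and 3 now follow from Lemma 5. $\blacksquare$

**Remark (the role of algebraic geometry).** It is needed only to make the randomized cost constant. A systematic Reed–Solomon code of dimension $m$ and length $15m$ also has properties (a) and (b). We may take it over $\mathbb F_q$ with $q$ a power of two in $[15m,30m)$. The same proof, with $w=32m\log q$, gives a protocol of cost $64\log q$ and the bound $\mathrm{cov}(F)\ge q^{3m}/2$. This is an elementary separation of $O(\log n)$ from $\Omega(n/2^k)$, which is enough for the class separations.

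**Remark (comparison with earlier functions).** The functions of [BDPW10, KLM24, KL25] can be computed with at most two equality tests. By its second assertion, Lemma 5 can give only a constant bound for them. Our proof depends on using a randomized protocol that is not based on equality testing.

## 6. Proof of Theorem 2

Let $r$ be the least power of two greater than $6k$. Put $q=r^2$ and $t=7k2^k$. For $n$ large enough, let $m$ be the largest power of $r$ with $tm\log q\le n$. Then $m=\Omega_k(n)$.

Read the first $tm\log q$ bits of $x_i$ as vectors $x_{i1},\dots,x_{it}\in\mathbb F_q^m$. With $E$ from Lemma 6, define

$$
G(x)=1\iff\sum_{j=1}^tE(x_{1j})*\dots*E(x_{kj})=0.
$$

**The protocol.** The public coins choose $\tau\in[L]$. Player $i$ sends $E(x_{ij})_\tau$ for all $j$, which takes $t\log q=O_k(1)$ bits and depends only on $x_i$. The protocol accepts if coordinate $\tau$ of the sum is zero. It always accepts when $G=1$. By Lemma 6(b), when $G=0$ it accepts with probability at most $2k/(r-1)\le1/3$.

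**The lower bound.** Fix $x_2,\dots,x_k$. As in Lemma 7(2), $G=1$ is implied by $2km+1$ homogeneous linear conditions on $x_1$. Hence

$$
\Pr[G=1]\ge q^{-(2km+1)}\ge r^{-6km}.
$$

Let $\chi$ be the trace character of $\mathbb F_q$, and put

$$
\Psi(x)=\chi\Big(\sum_{j=1}^t\sum_{\tau=1}^m\prod_{i=1}^k(x_{ij})_\tau\Big).
$$

By Lemma 6(a), $\Psi=1$ wherever $G=1$.

The $tm$ monomials in $\Psi$ use disjoint sets of variables. For each of them, the sum over a box is

$$
\sum_{\omega\in\{0,1\}^k}\prod_iu_i^{\omega_i}=\prod_i(u_i^0+u_i^1).
$$

So, for independent uniform $y_1,\dots,y_k\in\mathbb F_q$,

$$
\|\Psi\|_\square^{2^k}=\big(\mathbb E\,\chi(y_1\cdots y_k)\big)^{tm}=\Pr[y_2\cdots y_k=0]^{tm}\le(k/q)^{tm}\le r^{-tm}.
$$

Thus $\|\Psi\|_\square\le r^{-7km}$. Lemma 5 gives $\mathrm{cov}(G)\ge r^{km}=2^{\Omega_k(n)}$. $\blacksquare$

## 7. The limit of grid regularity

### 7.1 Proof of Theorem 3

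Put $h=6s$, $M=2^s$ and $I=[h]\times[M]$. For large $N$ we have $\ell\le|I|=N^{o(1)}$.

Make the following choices independently.

- Each row $x\in[N]$ receives a set $S_x=\{(1,v_1),\dots,(h,v_h)\}$, with independent uniform $v_i\in[M]$.
- Each column $y\in[N]$ receives a uniformly random subset $T_y\subseteq I$.

Set $A(x,y)=1$ exactly when $S_x\subseteq T_y$. With probability $1-o(1)$, the following three properties hold.

**(P1)** *Every row of $A$ has density at least $2^{-h-1}$.*

Given $S_x$, the entries of row $x$ are independent with mean $2^{-h}$. By Chernoff's bound, (P1) fails with probability at most $N\exp(-2^{-h}N/8)=o(1)$.

**(P2)** *For every $J\subseteq I$ with $|J|=\ell$ and every set $Y'$ of at least $\ell$ columns, less than $3/4$ of the pairs $(j,y)\in J\times Y'$ satisfy $j\in T_y$.*

Let $|Y'|=u\ge\ell$. By Hoeffding's inequality, a given pair $(J,Y')$ fails with probability at most $e^{-\ell u/8}\le N^{-3u}$. There are at most $|I|^\ell N^u\le N^{2u}$ such pairs. Finally, $\sum_{u\ge\ell}N^{-u}=o(1)$.

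**(P3)** *For every $J\subseteq I$ with $|J|=\ell$, fewer than $\ell$ rows satisfy $|S_x\cap J|\ge h/2$.*

A given row satisfies the inequality with probability at most

$$
2^h(\ell/M)^{h/2}=(4\ell)^{3s}\,2^{-3s^2}\le N^{-2}
$$

for large $N$. A union bound over $J$ and over sets of $\ell$ rows bounds the failure probability by $|I|^\ell N^\ell N^{-2\ell}=o(1)$.

Fix $A$ with these properties. By (P1) it has the required density. Let $d\ge20s$, let $A'\le A[X',Y']$ be $d$-regular of density $p$, and suppose $|Y'|\ge\ell$. We show that $|X'|<2\ell$.

For $j\in I$ let $X_j=\{x\in X':j\in S_x\}$. Call $j$ *popular* if $|X_j|\ge|X'|/(4M)$. For a popular $j$, define

$$
g(y)=\mathbb E_{x\in X_j}A'(x,y)\qquad(y\in Y').
$$

The condition on row densities gives $\mathbb Eg\ge(1-\varepsilon)p$. Jensen's inequality and (1) give

$$
\begin{aligned}
\mathbb Eg^2&=\mathbb E_{x,x'\in X_j}\,\mathbb E_yA'(x,y)A'(x',y)\\
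&\le\Big(\mathbb E_{x,x'\in X_j}\big(\mathbb E_yA'(x,y)A'(x',y)\big)^d\Big)^{1/d}\\
&\le(4M)^{2/d}(1+\varepsilon)^2p^2.
\end{aligned}
$$

Since $A'\le A$, we have $g(y)=0$ unless $j\in T_y$. Also $(4M)^{2/d}\le2^{1/5}$, because $d\ge20s$ and $s\ge2$. Cauchy–Schwarz now gives

$$
\Pr_{y\in Y'}[j\in T_y]\ge\frac{(\mathbb Eg)^2}{\mathbb Eg^2}\ge\Big(\frac{159}{161}\Big)^2\,2^{-1/5}>\frac34.
$$

By (P2), there are fewer than $\ell$ popular elements. Choose $J\subseteq I$ of size $\ell$ that contains all of them.

For a random $x\in X'$, the expected number of unpopular elements of $S_x$ is at most $|I|/(4M)=h/4$. By Markov's inequality, at least half the rows of $X'$ satisfy $|S_x\cap J|\ge h/2$. By (P3), $|X'|<2\ell$. $\blacksquare$

### 7.2 Consequence for the decomposition

For binary $N\times N$ matrices $A,B$ and even $d\ge640$, Theorem 1.3 of [CLW26] writes

$$
AB=\sum_{i=1}^KA_iB_i,\qquad K\le2^{O(d^2)},
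$$

with binary matrices $A_i\le A[X_i,Y_i]$ and $B_i\le B[Y_i,Z_i]$.

Let $u_i,v_i$ be the densities of $A_i,B_i$, and let $V_i=|X_i||Y_i||Z_i|$. The decomposition satisfies

$$
\sum_i(u_iv_i)^{1/4}V_i\le1024N^3. \tag{3}
$$

Each piece is of at least one of three types:

- *low-density*: $\min(u_i,v_i)\le2^{-d}$;
- *tiny*: $|Y_i||Z_i|<2^d$;
- *regular*: $A_i$ and $B_i^T$ are $d$-regular.

Call any decomposition satisfying these conditions, with any number $K$ of pieces, a *$d$-decomposition*.

To test for a triangle against a third matrix $C$, the algorithm of [CLW26] reads $A_i$, $B_i$ and $C[X_i,Z_i]$ for each piece. For a tiny piece it enumerates all $V_i$ triples.

**Corollary 9.**

1. For every large even $d$, there are matrices $A,B$ all of whose $d$-decompositions have $2^{\Omega(d^2)}$ pieces.
2. For every large $N$, there are $N\times N$ matrices $A,B$ with the following property. For every $d\ge20\lceil\sqrt{\log N}\rceil$ and every $d$-decomposition, the reading and enumeration above take at least $N^3/2^{O(\sqrt{\log N})}$ steps.

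*Proof.* Take $A$ from Theorem 3, let $B$ be all ones, and let $d\ge20s$. The entries of $AB$ sum to at least $2^{-6s-1}N^3$. Piece $i$ contributes at most $\min(u_i,v_i)V_i$ to this sum.

A low-density piece satisfies $\min(u_i,v_i)\le2^{-d/2}(u_iv_i)^{1/4}$. By (3), all such pieces together contribute at most

$$
1024\cdot2^{-10s}N^3\le2^{-6s-2}N^3.
$$

Hence

$$
\sum_{i\text{ tiny or regular}}V_i\ge2^{-6s-2}N^3. \tag{4}
$$

For part 1, given $d$, take $s=\lfloor d/20\rfloor$ and $N=2^{s^2}$. By Theorem 3, a regular piece has $V_i\le2\ell N^2$. A tiny piece has $V_i\le2^dN$, which is at most $2\ell N^2$ for large $d$. So (4) gives

$$
K\ge2^{-6s-3}N/\ell=2^{\Omega(d^2)}.
$$

For part 2, a tiny piece costs $V_i$ steps. By Theorem 3, reading a regular piece costs at least

$$
|Y_i||Z_i|+|X_i||Z_i|=\frac{V_i}{|X_i|}+\frac{V_i}{|Y_i|}\ge\frac{V_i}{2\ell}.
$$

Summing these costs and applying (4) proves the claim. $\blacksquare$

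For smaller $d$, the threshold $2^{-d}$ already limits the guaranteed saving on low-density pieces to $2^{O(\sqrt{\log N})}$. So no choice of $d$ improves the exponent $1/2$ in the analysis of [CLW26].

## 8. What remains open

Theorem 1 settles the explicit separation problem for every fixed number of players. It does not improve the lower bound for the particular function of [KLM24], or for any function computable with a constant number of equality tests. It also remains open whether a different combinatorial method can save more than $2^{O(\sqrt{\log N})}$ for BMM.
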